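\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\stmt}[1]{\par\medskip\noindent{\it #1}:\ }
\newcommand{\done}{\hfill$\square$\par\medskip}

\begin{document}
\title{Universality of the large $N$ Wilson loop transition\\ in weakly coupled lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The gap in the spectrum of an $SU(N)$ Wilson loop matrix is conjectured to close at infinite $N$ in the same way in dimensions 3 and 4 as in dimension 2. We prove this for long timelike rectangles, thin or smeared, in Hamiltonian lattice gauge theory in every dimension $d\ge3$. The 't~Hooft coupling is small but fixed, and the estimates are uniform in the volume. The gap closes with a cube-root cusp, at a size set by the Coulomb energy of the sources. Around a critical point read off from the configuration, the eigenvalues converge on the scale $N^{-3/4}$ to the Pearcey process, in a window of width $N^{-1/2}$ in the smearing parameter. The characteristic polynomial, averaged over the timelike links of the loop, converges to the conjectured scaling function.
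\end{abstract}

\section{Introduction}

Durhuus and Olesen~\cite{DO} discovered that in two dimensions the spectral gap of a Wilson loop matrix $W$ at $N=\infty$ closes at a critical area. The transition was later understood as a shock in Burgers' equation~\cite{BN,Nb}. Narayanan and Neuberger~\cite{NN} conjectured that it occurs in $d=3,4$ too, in the same universality class. In Neuberger's lectures~\cite{N} the hypothesis takes the following form. Let $y\propto\xi N^{-3/4}$, and let the distance from criticality be proportional to $\alpha N^{-1/2}$. Then the normalized average of $\det(e^{y/2}+e^{-y/2}W)$ should tend to
\begin{equation}
\zeta(\xi,\alpha)=\int_{-\infty}^{\infty}du\,e^{-u^4-\alpha u^2+\xi u}.
\label{zeta}
\end{equation}

For $d>2$ the evidence for this critical behavior is numerical, the strongest being that of Lohmayer and Neuberger~\cite{LN}. Much is known rigorously in $d=2$, where $W$ is a Brownian motion on the group~\cite{Biane,CDK,AL}. In four dimensions such a diffusion has been used as an approximate model~\cite{BLNT}, and simulations show that it is not exact~\cite{LN}.

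Here we prove the critical behavior in every $d\ge3$, taking $N\to\infty$ at fixed weak coupling. The main result is Theorem 3. It gives the function (\ref{zeta}) with the exponents $1/2$ and $3/4$. It also gives the joint law of the critical eigenvalues, which the hypothesis does not address. The proof rests on two facts about the gauge theory. Gauss' law makes a timelike loop contain an exact two-dimensional factor, at any coupling (Theorem 1). At weak coupling the other factor can be controlled in operator norm, uniformly in $N$ and in the volume (Theorem 2).

The setting differs from that of~\cite{N} in three ways. Time is continuous. The width and thickness of the loop are fixed in lattice units, so nothing is claimed about the continuum limit. The nonuniversal constants are explicit functions of a second loop measured on the same configuration, and averages are conditional on that loop.

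\section{Abelian loops}

Space has dimension $D=d-1\ge2$. The loop is a rectangle of duration $T$ whose timelike sides sit at $x_1=0$ and $x_2=Le_1$ in $\Z^D$, with $L\ge2$.

\subsection{Smeared charges}

A timelike side is smeared by averaging staples. A {\it profile} is a probability distribution $p$ on spatial paths $\gamma$ of length less than $L$ starting at $x_1$. We require that the empty path have weight $w>0$, and that no other path of positive weight end at $x_1$. At $x_2$ we use the mirror images of these paths.

For $0\le f\le1$, define $p^f$ by moving the weight $fw$ from the empty path to the $2D$ one-step paths, in equal parts. For $w=1$ this is one step of APE smearing~\cite{APE} with parameter $f$. The thin loop has $w=1$ and $f=0$.

Let $q_i$ be the distribution of the endpoint of the path from $x_i$ under $p^f$. The charge density is $q=q^f=q_1-q_2$.

\subsection{Coulomb energy}

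Twice the Coulomb energy of $q$ is
\begin{equation}
r_f=\langle q,(-\nabla^2)^{-1}q\rangle=\int_{[-\pi,\pi]^D}\frac{d^Dk}{(2\pi)^D}\frac{|\tilde q(k)|^2}{4\sum_\mu\sin^2(k_\mu/2)} .
\end{equation}
Put $s=w(1-f)$. Then $q^f=q^1+\frac{s}{2D}(-\nabla^2)(\delta_{x_1}-\delta_{x_2})$. The function $q^1$ vanishes at $x_1$ and $x_2$ and is positive at $-e_1$. Therefore
\begin{equation}
r_f=r_1+s^2/D,\qquad r_1>0 .
\label{rf}
\end{equation}
The principles of Dirichlet and Thomson give
\begin{equation}
r_f=\sup_\varphi\frac{\langle q,\varphi\rangle^2}{\|\nabla\varphi\|^2}=\inf_{\operatorname{div}J=q}\|J\|^2 .
\label{var}
\end{equation}
Both the potentials $\varphi$ and the flows $J$ may be taken finitely supported, because free and wired currents coincide on $\Z^D$~\cite{LP}.

\subsection{Summary of section}

The number $r_f$ is approximated from below by local potentials and from above by local flows. Both approximations will be used in the nonabelian theory.

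\section{The nonabelian holonomy}

\subsection{Definition}

We give $su(N)$ the inner product $\langle X,Y\rangle=N\Tr X^\dagger Y$, with norm $|X|$, and write $\Delta$ for the resulting Laplacian on $SU(N)$. For a matrix, $\|\cdot\|$ is the operator norm. A Brownian motion of rate $c$ has generator $\frac c2\Delta$. We write $B_t$ for the one of rate 1 with $B_0=1$. It describes a two-dimensional loop whose area times 't~Hooft coupling is $t$.

Space is a torus of even side $K\ge4L$. The Kogut--Susskind Hamiltonian~\cite{KS} with 't~Hooft coupling $\lambda$ is
\begin{equation}
\mathcal H=-\frac\lambda2\sum_{\text{links }e}\Delta_e+\frac N\lambda\sum_{\text{plaquettes }P}\re\Tr(1-U_P).
\end{equation}
Its normalized ground state $\Omega$, of energy $E_0$, is smooth, positive and gauge invariant. The Euclidean vacuum in temporal gauge is the stationary reversible diffusion with law $\Omega^2dU$ that solves
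\begin{equation}
\circ dU_e\,U_e^{-1}=\sqrt\lambda\,d\beta_e+\lambda\nabla_e\log\Omega\,dt .
\label{sde}
\end{equation}
The $\beta_e$ are independent standard Brownian motions in $su(N)$, and $\circ$ denotes a Stratonovich differential.

Let $U_\gamma$ be the product of links along $\gamma$, and put $dX_\gamma=\circ dU_\gamma U_\gamma^{-1}$. The infinitesimal staple along $\gamma$ is $1-dX_\gamma$. The smeared timelike sides are therefore defined by
\begin{equation}
dS_i=-S_i\circ\sum_{\gamma\text{ from }x_i}p^f_\gamma\,dX_\gamma,\qquad S_i(0)=1 .
\label{S}
\end{equation}
With $H(U)$ the straight Wilson line from $x_1$ to $x_2$, the loop matrix is
\begin{equation}
W_{T,f}=S_1(T)\,H(U_T)\,S_2(T)^{-1}H(U_0)^{-1}.
\end{equation}
We take a version continuous in $(T,f)$. We write $\overline W_T=W_{T,1}$, and let $\mathcal G$ be the $\sigma$-algebra generated by all the $\overline W_T$.

\subsection{An exact two-dimensional factor}

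Integrating out the timelike links of a loop is familiar as the multihit method~\cite{PPR}. In continuous time it gives the whole conditional law.

\stmt{Theorem 1} For all $\lambda$ and $N$, the law of $W_{T,f}$ given $\mathcal G$ is that of $B_t\overline W_T$, where $B$ is independent of $\mathcal G$ and
\begin{equation}
t=\lambda T(r_f-r_1)=\lambda Tw^2(1-f)^2/D .
\label{t}
\end{equation}
The parameters $T$ and $f$ may be $\mathcal G$-measurable.

\stmt{Proof} Orient the links at $x_1$ and $x_2$ outwards, and let $X_i$ be the mean of $X_e$ over the $2D$ links at $x_i$. By gauge invariance of $\Omega$, the drifts in (\ref{sde}) cancel in this mean. Solve $dG_i=-G_i\circ dX_i$ with $G_i(0)=1$. Let $\bar U$ be the gauge transform of $U$ by $G_1$ at $x_1$ and $G_2$ at $x_2$.

For a link $e$ at $x_i$ put $\beta'_e=\int\Ad(G_i)d\beta_e$, and let $\bar\beta_i$ be the mean of these $2D$ processes. By L\'evy's theorem, the $\beta'_e$ and the $\beta_e$ of the other links are independent Brownian motions. The process $X_e-X_i$ has no covariation with $G_i$, so
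\[
\circ d\bar U_e\bar U_e^{-1}=\sqrt\lambda\,d(\beta'_e-\bar\beta_i)+\lambda\nabla_e\log\Omega(\bar U)\,dt .
\]
The other links of $\bar U$ obey (\ref{sde}). The differences $\beta'_e-\bar\beta_i$ are independent of the means. Hence $\bar U$, $\bar\beta_1$ and $\bar\beta_2$ are independent.

No path charged by $p^1$ ends at $x_1$ or $x_2$. For such a path from $x_i$ we have $\bar U_\gamma=G_iU_\gamma$, and so $d\bar X_\gamma=\Ad(G_i)\circ(dX_\gamma-dX_i)$. Also $\sum p^f_\gamma dX_\gamma=\sum p^1_\gamma dX_\gamma-s\,dX_i$. It follows that $\tilde S_i=S_iG_i^{-1}$ obeys
\[
d\tilde S_i=\tilde S_i\circ\Big(-\sum p^1_\gamma\,d\bar X_\gamma+s\sqrt\lambda\,d\bar\beta_i\Big).
\]
The solution $\bar S_i$ for $s=0$ is a function of $\bar U$. The ratio $Y_i=\tilde S_i\bar S_i^{-1}$ satisfies
\[
dY_i=s\sqrt\lambda\;Y_i\circ\Ad(\bar S_i)\,d\bar\beta_i .
\]
Given $\bar U$, the $Y_i$ are thus independent Brownian motions of rate $s^2\lambda/2D$. With $A=\bar S_1H(\bar U_T)\bar S_2^{-1}$ we have $\overline W_T=AH(\bar U_0)^{-1}$ and
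\[
W_{T,f}=Y_1\,(AY_2^{-1}A^{-1})\,\overline W_T .
\]
The heat kernel is invariant under conjugation and inversion. This proves the claim given $\bar U$, and hence given $\mathcal G$. \done

\subsection{Burgers' equation in any dimension}

On the $k$-th antisymmetric representation, $-\Delta=k(N-k)(N+1)/N^2$. Put $t'=t(1+1/N)$ and
\[
O(y,t;V)=\big\langle\det(e^{y/2}+e^{-y/2}B_tV)\big\rangle,\qquad V\in SU(N).
\]
Expanding the determinant in antisymmetric characters gives
\begin{equation}
O(y,t;V)=e^{-Nt'/8}\sqrt{\frac N{2\pi t'}}\int_\R dx\,e^{-Nx^2/2t'}\,O(y+x,0;V).
\label{heat}
\end{equation}
By Theorem 1, averaging over $V=\overline W_T$ gives the unconditional average characteristic polynomial $O_N$ of $W_{T,f}$. So at fixed $T$, with $t'$ varied through $f$, the function $\phi=-N^{-1}\partial_y\log O_N$ obeys
\begin{equation}
\partial_{t'}\phi+\phi\,\partial_y\phi=\frac1{2N}\partial_y^2\phi .
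\end{equation}
This is the equation found in~\cite{Nb} for $d=2$.

\subsection{Summary of section}

The dependence on $f$ is exactly two-dimensional. The dimension and the interactions enter only through the initial condition $\overline W_T$. Universality still requires that this initial condition be well behaved.

\section{Two dimensions with a deformed initial condition}

This section concerns $B_tV$ for a fixed matrix $V$, and its methods are standard. The Pearcey process goes back to~\cite{BH}. It was obtained for general initial data on the line in~\cite{CP}, and for Brownian bridges on the circle in~\cite{LW}. We derive the version that we need.

\subsection{The density at $N=\infty$}

For a probability measure $\mu$ on angles, define
\begin{equation}
g(u)=\int\frac12\cot\frac{u-a}2\,d\mu(a),\qquad m(u)=\int\frac{d\mu(a)}{4\sin^2\frac{u-a}2},\qquad F_t(u)=u+tg(u).
\end{equation}
Off the support, $m=-g'$. For real $u$ the function $m$ takes values in $[\frac14,\infty]$ and is lower semicontinuous in the pair $(\mu,u)$. Put
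\begin{equation}
t_*(\mu)=1/\min_{u\in\R}m(u)\in[0,4].
\end{equation}

We use two known results. They are stated in the references for $U(N)$, whose Brownian motion is $B_t$ times an independent phase with angle of order $1/N$.
\begin{itemize}
\item[(A)] \cite{Biane,CDK} The spectral measure of $B_t$ converges in probability to a law $\nu_t$, and the spectrum converges to the support of $\nu_t$ in Hausdorff distance. The law $\nu_t$ is symmetric. It and its support depend continuously on $t$. Its density is positive inside an arc that avoids $\pi$ if $0<t<4$, away from $\pi$ if $t=4$, and everywhere if $t>4$.
\item[(B)] \cite{Biane,Zhong} If the spectral measure of $V$ tends to $\mu$, that of $B_tV$ tends to the free convolution $\mu\boxtimes\nu_t$. Set $v(x)=0$ if $m(x)\le1/t$. Otherwise let $v(x)$ be the unique $v>0$ with $\im F_t(x+iv)=0$. Then $v$ is continuous, and $x\mapsto F_t(x+iv(x))$ is an increasing homeomorphism of $\R$. The density of $\mu\boxtimes\nu_t$ is given by
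\begin{equation}
\rho\big(F_t(x+iv(x))\big)=v(x)/\pi t .
\label{rho}
\end{equation}
Both $v$ and $\rho$ are analytic where they are positive. Above the graph of $v$, one has $g_{\mu\boxtimes\nu_t}\circ F_t=g$.
\end{itemize}
In particular, $\rho>0$ everywhere exactly when $t>t_*(\mu)$.

\subsection{Admissible initial conditions}

Call $\mu$ {\it $\eta$-close} to $\nu_s$ if their Wasserstein distance is at most $\eta$ and the support of $\mu$ lies within $\eta$ of that of $\nu_s$.

\stmt{Lemma 1} Fix $\epsilon>0$, $s_0<\infty$ and $s_1<4$. For small enough $\eta$, the following holds whenever $\mu$ is $\eta$-close to $\nu_s$. If $s\le s_0$, then $|t_*(\mu)-(4-s)_+|\le\epsilon$. If $s\le s_1$, then $m$ has a unique minimizer $u_*$ modulo $2\pi$. It lies within $\epsilon$ of $\pi$, at a distance at least $\delta_0(s_1)>0$ from the support.

\stmt{Proof} It suffices to consider sequences $\mu_n$ with $\eta_n\to0$ and $s_n\to s$. The function $m_{\nu_s}$ is infinite wherever the density of $\nu_s$ is positive. For $s=4$ it is also infinite at $\pi$, where the density vanishes like a cube root. So for $s\ge4$, lower semicontinuity gives $t_*(\mu_n)\to0$.

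For $s<4$, the function $m_{\nu_s}$ is symmetric and strictly convex on the closed gap, so $\pi$ is its only minimizer. Differentiating $g_{\nu_s}(u+\frac s2\cot\frac u2)=\frac12\cot\frac u2$ at $\pi$ gives $m_{\nu_s}(\pi)=1/(4-s)$. Near $\pi$, $m_{\mu_n}\to m_{\nu_s}$ uniformly. Together with lower semicontinuity, this shows that the minima converge and that all minimizers tend to $\pi$. Strict convexity near $\pi$ gives uniqueness. \done

For such an $\eta$, let $\mathcal M$ be the set of measures that are $\eta$-close to some $\nu_s$ with $s\le s_1$. It is weakly compact. For $\mu\in\mathcal M$ define
\begin{equation}
\kappa=\Big(\frac{m''(u_*)}{24}\Big)^{1/4},\qquad\theta_t=u_*+tg(u_*),\qquad\sigma=\frac1t-\frac1{t_*}.
\end{equation}
The quantities $u_*$, $g(u_*)$, $t_*$ and $\kappa$ are continuous on $\mathcal M$, and the last two are positive.

\subsection{The non-analyticity}

Since $m'(u_*)=0$,
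\begin{equation}
F_t(u_*+u)=\theta_t+t\,[\sigma u-4\kappa^4u^3+O(u^4)].
\label{cubic}
\end{equation}
For $t$ slightly below $t_*$, the set where $v=0$ is a single interval per period. Its ends are at $u\simeq\pm(\sigma/12\kappa^4)^{1/2}$. Where $v>0$ and $u=x+iv$ is small, (\ref{cubic}) gives $v^2=3x^2-\sigma/4\kappa^4+O(|u|^3)$. Inserting this in (\ref{rho}) yields the three laws of Durhuus and Olesen:
\begin{equation}
\begin{aligned}
t\uparrow t_*:&\quad\text{width of the gap}\simeq\frac{2t_*}{3\sqrt3\,\kappa^2}\,\sigma^{3/2},\\
t=t_*:&\quad\rho(\theta)\simeq\frac{\sqrt3}{2\pi t_*}\Big(\frac{|\theta-\theta_{t_*}|}{4t_*\kappa^4}\Big)^{1/3},\\
t\downarrow t_*:&\quad\min\rho\simeq\frac{|\sigma|^{1/2}}{2\pi t_*\kappa^2}.
\end{aligned}
\label{laws}
\end{equation}
At $t=t_*$ the density has no other zero.

\subsection{Average characteristic polynomial and eigenvalues}

At finite $N$ we compute $u_*$, $t_*$ and $\kappa$ from the spectral measure of $V$ itself, and set
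\begin{equation}
\alpha_N=\frac{\sqrt N\,\sigma}{2\kappa^2},\qquad\ell=t\kappa N^{-3/4}.
\label{scal}
\end{equation}
For $V=1$ one has $t_*=4$ and $\kappa^4=1/192$. Then $\alpha_N=\sqrt{3N}(4/t-1)$, and $\ell=(4/3N^3)^{1/4}$ at $t=4$. These are the variables used in~\cite{N}.

The Pearcey process is the determinantal point process on $\R$ with kernel
\begin{equation}
\mathcal K_\alpha(\xi,\xi')=\frac1{(2\pi i)^2}\int_{i\R}dz\int dz'\,\frac{e^{-z^4+\alpha z^2-\xi'z+z'^4-\alpha z'^2+\xi z'}}{z-z'} .
\label{pearcey}
\end{equation}
Here $z'$ runs from $\pm e^{i\pi/4}\infty$ to $0$ and from $0$ to $\pm e^{-i\pi/4}\infty$.

\stmt{Proposition} Let $V_N\in SU(N)$ have spectral measures $\mu_N\in\mathcal M$, and choose $t=t_N$ so that $\alpha_N\to\alpha$.
\begin{itemize}
\item[(a)] There are constants $\mathcal N_N$ such that, locally uniformly in $\xi\in\mathbb C$,
\begin{equation}
\mathcal N_N\,e^{iNg(u_*)y}\,O(y,t;V_N)\to\zeta(\xi,\alpha),\qquad y=i(\theta_t-\pi)+\ell\xi .
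\label{poly}
\end{equation}
\item[(b)] Let $\theta_j$ be the eigenangles of $B_tV_N$. The points $(\theta_j-\theta_t)/\ell$ converge in law to the Pearcey process with parameter $\alpha$.
\end{itemize}
For a symmetric spectrum, $g(u_*)=0$ and $\theta_t=\pi$. The phase and the shift in (\ref{poly}) are then absent.

\stmt{Proof} We may assume that $\mu_N\to\mu\in\mathcal M$. Let $a_j$ be the eigenangles of $V_N$, and put $P(u)=\prod_j\sin\frac{u-a_j}2$. Then $O(y,0;V_N)$ is a constant times $P(\pi-iy)$. From now on we measure all angles from $u_*$, and define
\[
I_N(u)=\frac{u^2}{2t_*}-ug(0)+\frac1N\log\frac{P(u)}{P(0)} .
\]
Near $0$ we have $I_N(u)=-\kappa^4u^4+O(|u|^5)$, uniformly in $N$. For $\theta=\theta_t+\vartheta$,
\begin{equation}
e^{N(z-\theta)^2/2t}\,\frac{P(z)}{P(0)}=\exp N\Big[I_N(z)+\frac{\sigma z^2}2-\frac{\vartheta z}t+\frac{\theta^2}{2t}\Big].
\label{expo}
\end{equation}

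Put $c_j=\sin^{-2}(a_j/2)\ge1$, so that $1/t_*=\sum_jc_j/4N$. For real $x$, Bernoulli's inequality gives
\begin{equation}
\begin{aligned}
\re I_N(ix)&=\frac1N\sum_j\Big[\frac12\log\Big(1+c_j\sinh^2\frac x2\Big)-\frac{c_jx^2}8\Big]\\
&\le\log\cosh\frac x2-\frac{x^2}8\le-c\min(x^4,x^2).
\end{aligned}
\label{down}
\end{equation}

(a) By (\ref{heat}) and Cauchy's theorem, $O$ is a constant times the integral of (\ref{expo}) over $i\R$, with $t'$ in place of $t$ and $\vartheta=-i\ell\xi-tg(0)/N$. Replacing $t$ by $t'$ changes $\alpha_N$ by $O(N^{-1/2})$. The term $N\theta^2/2t'$ equals a constant, minus $iNg(0)y$, plus $o(1)$. Put $z=-iu/(\kappa N^{1/4})$. The rest of the exponent tends to $-u^4-\alpha u^2+\xi u$, and (\ref{down}) gives dominated convergence.

(b) A rotation of order $1/N$ does not affect the limit, so we may use Brownian motion on $U(N)$. Suppose first that the $a_j\in(0,2\pi)$ are distinct. Weyl's character formula shows that the density of the $\theta_k$ is proportional to $\det[\psi(\theta_k-a_j)]\det[e^{in\theta_k}]$, as in~\cite{HW}. Here $n=-\frac{N-1}2,\dots,\frac{N-1}2$ and
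\[
\psi(\theta)=\sqrt{\frac N{2\pi t}}\sum_{k\in\Z}(-1)^{k(N-1)}e^{-N(\theta-2\pi k)^2/2t}.
\]
The functions $\chi_j(z)=P(z)/[2P'(a_j)\sin\frac{z-a_j}2]$ lie in the span of the $e^{inz}$, and $\chi_j(a_k)=\delta_{jk}$. Their backward heat evolutions
\[
\hat\chi_j(\theta')=\sqrt{\frac N{2\pi t}}\int_{i\R}\frac{dz}i\,e^{N(z-\theta')^2/2t}\chi_j(z)
\]
are therefore biorthogonal to the $\psi(\cdot-a_k)$. So the eigenangles are determinantal, with kernel $\sum_j\psi(\theta-a_j)\hat\chi_j(\theta')$.

Let $\Sigma$ be the union of the graphs of $\pm v$, where $v$ belongs to the limit $\mu$ at time $t_*(\mu)$. By Lemma 1, $v$ vanishes only on $2\pi\Z$. Thus $\Sigma$ is a chain of closed lenses, which we orient counterclockwise. By (\ref{cubic}) they meet the real axis at the angle $\pi/3$. Each lens encloses one period of the zeros of $P$, and $\Sigma$ stays a fixed distance from these zeros. For $z\in i\R$ no lens encloses a point of $z+2\pi\Z$. The residue theorem turns the kernel into
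\begin{equation}
\frac N{t(2\pi i)^2}\int_{i\R}dz\int_\Sigma dz'\,\frac{e^{N(z-\theta')^2/2t}P(z)}{e^{N(z'-\theta)^2/2t}P(z')}\,\frac1{2\sin\frac{z-z'}2}.
\label{kernel}
\end{equation}
By continuity this also holds when some $a_j$ coincide.

On $\Sigma$, $\re I_N$ converges locally uniformly to $\re I$, where
\[
I'(u)=[F_{t_*}(u)-F_{t_*}(0)]/t_*
\]
is computed with $\mu$. By (B), $I'$ is real on $\Sigma$ and has the sign of $\re u$. So $\re I$ increases strictly along $\Sigma$ away from $0$. Near $0$ we have $-\re u^4\simeq|u|^4/2$ on $\Sigma$. Far from $0$ we have $\re I_N=(\re u)^2/2t_*+O(|u|)$. Hence, for large $N$,
\begin{equation}
\re I_N(u)\ge c\min(|u|^4,|u|^2),\qquad u\in\Sigma .
\label{up}
\end{equation}

The last factor in (\ref{kernel}) is bounded by $C+C/(|z|+\operatorname{dist}(z',2\pi\Z))$, which is locally integrable. Insert (\ref{expo}) with $\theta=\theta_t+\ell\xi$ and $\theta'=\theta_t+\ell\xi'$. Drop the factor $e^{N(\theta'^2-\theta^2)/2t}$, which cancels in determinants, and rescale $z$ and $z'$ by $\kappa N^{1/4}$. By (\ref{down}), (\ref{up}) and dominated convergence, $\ell$ times the kernel converges locally uniformly. The limit is (\ref{pearcey}) with rays at the angle $\pi/3$, and these can be turned to $\pi/4$. Locally uniform convergence of the kernels implies convergence in law. \done

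\subsection{Summary of section}

All initial conditions in $\mathcal M$ give the same critical behavior. The Proposition holds along every sequence in $\mathcal M$, so its limits are uniform on $\mathcal M$. Membership in $\mathcal M$ excludes even a single stray eigenvalue. This is why the next section works in operator norm.

\section{Higher dimensions}

\subsection{Motion in operator norm}

We have no formula for the drift in (\ref{sde}). The forward--backward decomposition of Lyons and Zheng~\cite{LZ} eliminates it. For a generator $\mathcal L$, write $\Gamma(h)=\mathcal Lh^2-2h\mathcal Lh$.

\stmt{Lemma 2} Let $\omega_t$ be a stationary reversible diffusion on a compact manifold, and let $\Psi$ be a smooth $N\times N$ matrix function on it, $N\ge2$. Suppose that $\Gamma(\re n^\dagger\Psi n')\le\sigma_0/N$ on a closed set $\mathcal A$, for all unit vectors $n,n'$. Then
\[
\Prob\Big(\omega_{[0,T]}\subset\mathcal A,\ \sup_{t\le T}\|\Psi(\omega_t)-\Psi(\omega_0)\|>a\Big)\le\exp N\Big(10-\frac{a^2}{18\sigma_0T}\Big).
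\]

\stmt{Proof} Let $h=\re n^\dagger\Psi n'$ and $M_t=h(\omega_t)-h(\omega_0)-\int_0^t\mathcal Lh$. Let $\hat M$ be the same martingale for the reversed path $\omega_{T-t}$. Then
\[
2[h(\omega_t)-h(\omega_0)]=M_t-\hat M_T+\hat M_{T-t}.
\]
The unit sphere has a $\frac14$-net with at most $9^{2N}$ points, and $\|A\|\le2\max\re n^\dagger An'$ over this net. On the event in question, one of the two martingales therefore exceeds $a/3$ in absolute value for some pair $n,n'$ in the net. Its quadratic variation is at most $\sigma_0T/N$. The exponential martingale inequality bounds the probability by $4\cdot9^{4N}e^{-Na^2/18\sigma_0T}$. \done

\subsection{Small plaquettes}

\stmt{Lemma 3} For every plaquette $P$, every $N\ge2$ and every even $K$,
\[
\Prob\Big(\sup_{t\le1}\|U_P(t)-1\|>a\Big)\le2\exp N\Big(10-\frac{a^2}{648\lambda}\Big).
\]

\stmt{Proof} We use Gaussian domination~\cite{FSS}. Cut the torus into mirror halves by two planes that bisect links, one plane passing through $P$. Write each cut link as a product of two half-links, each with kinetic term $-\frac\lambda4\Delta$. The function $\Omega$ of the products is a positive eigenfunction of the enlarged Hamiltonian. It is therefore the ground state, and the enlarged diffusion projects onto (\ref{sde}).

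Each cut plaquette is conjugate to $AA'^{-1}$. Here $A$ is the product of a half-link, a link and a half-link on one side, and $A'$ is its mirror image. With the Hilbert--Schmidt norm $\|\cdot\|_2$,
\[
\mathcal H=\mathcal H_0\otimes1+1\otimes\mathcal H_0+\frac N{2\lambda}\sum_{\rm cut}\|A-A'\|_2^2 .
\]
Let $\Psi=A-A'$ for the plaquette $P$, so that $\|\Psi\|=\|U_P-1\|$. Let $\mathcal H(b)$ be obtained by replacing $\Psi$ by $\Psi-b$, for a constant matrix $b$.

By the Feynman--Kac formula, $Z(b)=\langle1,e^{-\beta\mathcal H(b)}1\rangle$ is the integral of
\[
\exp\Big(-\frac N{2\lambda}\|\mathbf A(\omega)-\mathbf A(\omega')-\mathbf b\|^2_{L^2[0,\beta]}\Big)
\]
against two copies of one positive measure on histories of a half. Here $\mathbf A$ lists all the half-plaquettes, and $\mathbf b$ equals $b$ at $P$ and $0$ elsewhere. The Gaussian kernel is positive definite and translation invariant, so the Cauchy--Schwarz inequality gives $Z(b)\le Z(0)$. Letting $\beta\to\infty$ yields $\mathcal H(b)\ge E_0$. Another use of the Feynman--Kac formula then gives
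\[
\Big\langle\exp\frac N\lambda\int_0^1\re\Tr b^\dagger\Psi\,dt\Big\rangle\le e^{N\|b\|_2^2/2\lambda}.
\]
Take $b=\frac a6nn'^\dagger$. Markov's inequality and the net of Lemma 2 show that $\|\int_0^1\Psi\,dt\|\le a/3$, except with probability $\exp N(10-a^2/72\lambda)$. Lemma 2 applies to $\Psi$ with $\sigma_0=4\lambda$. It gives $\sup_{t\le1}\|\Psi_t-\Psi_0\|\le a/3$, except with probability $\exp N(10-a^2/648\lambda)$. When both bounds hold, $\sup_{t\le1}\|\Psi_t\|\le a$. \done

\subsection{Removing the Coulomb noise}

A critical loop has $T$ of order $1/\lambda$, so adding up plaquette bounds of size $\sqrt\lambda$ is useless. Instead we subtract from the generator almost all of the Coulomb diffusion. The potential in (\ref{var}) shows that what remains is still a diffusion. The flow in (\ref{var}) shows that this diffusion hardly moves the loop.

\stmt{Theorem 2} Fix $d$, $L$, a profile, $f\in[0,1]$, $\tau_0$ and $\epsilon>0$. There are $\lambda_0>0$ and $K_0$ with the following property. For all $\lambda\le\lambda_0$, all even $K\ge K_0$ and all $N\ge2$, the gauge theory can be coupled with $B$ so that
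\begin{equation}
\Prob\Big(\sup_{\lambda r_fT\le\tau_0}\|W_{T,f}-B_{\lambda r_fT}\|>\epsilon\Big)\le e^{-N/\epsilon}.
\end{equation}

\stmt{Proof} Write $r=r_f$, $p=p^f$ and $T_0=\tau_0/\lambda r$. We shall choose $\eta$ small, then $\delta$, and then $\lambda$. Put $r'=(1-2\eta)r$.

\medskip\noindent{\it Step 1: the state space.} For $X=(X_e)$, let $\mathcal V_X$ be the vector field
\[
\delta U_e=X_eU_e,\qquad\delta S_i=-S_i\sum_\gamma p_\gamma\,\delta U_\gamma U_\gamma^{-1}
\]
on triples $(U,S_1,S_2)$. It preserves Haar measure. By (\ref{sde}) and (\ref{S}), the triple has the generator
\[
\mathcal L=\frac\lambda2\,\Omega^{-2}\sum_X\mathcal V_X\,\Omega^2\,\mathcal V_X ,
\]
summed over an orthonormal basis. This operator is symmetric for $\Omega^2dU\,dS_1dS_2$. We write $|\mathcal VF|^2=\sum_X(\mathcal V_XF)^2$.

A gauge transformation $G$ acts on $S_i$ by $S_i\mapsto S_iG(x_i)^{-1}$. The action on triples is free and commutes with $\mathcal L$. The process therefore projects to a diffusion $\omega$ on the compact quotient manifold. It is stationary, because a gauge transformation turns Haar distributed $S_i(0)$ into $1$ without changing the law of $U_0$. The matrix $\hat H=S_1HS_2^{-1}$ is a function on the quotient, and
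\[
W_{T,f}=\hat H(\omega_T)\hat H(\omega_0)^{-1}.
\]
For a real function $F$ on the quotient, define $Z_i\in su(N)$ by $\delta F=\langle Z_i,Y\rangle$ when $\delta S_i=S_iY$. Put $|Z|^2=|Z_1|^2+|Z_2|^2$.

\medskip\noindent{\it Step 2: local data.} By (\ref{var}) there is a finitely supported $\varphi$ with $\langle q,\varphi\rangle=2$ and $\|\nabla\varphi\|^2\le4(1+\eta)/r$. We may take it odd under the reflection that exchanges $x_1$ and $x_2$. Then $\langle q_1,\varphi\rangle=1=-\langle q_2,\varphi\rangle$. The even function $\varphi_+=|\varphi|/\langle q_1,|\varphi|\rangle$ satisfies
\[
\langle q_i,\varphi_+\rangle=1,\qquad\|\nabla\varphi_+\|\le\|\nabla\varphi\|,\qquad\nabla\varphi_+\perp\nabla\varphi .
\]
There is also a finitely supported flow $J$ with divergence $q$ and $\|J\|^2\le(1+\eta)r$. Regarding paths as unit flows, we can write
\begin{equation}
J=\sum_{\gamma:\,x_1\to x_2}c_\gamma\gamma-\sum_{\gamma\text{ from }x_1}p_\gamma\gamma+\sum_{\gamma\text{ from }x_2}p_\gamma\gamma ,
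\label{J}
\end{equation}
with finitely many real $c_\gamma$ of sum 1. Indeed, a finitely supported unit flow from $x_1$ to $x_2$ is the straight path plus a combination of cycles, and each cycle is a difference of two paths.

Let $Q$ be a box that contains all these paths and a neighborhood of the support of $\varphi$. Choose $K_0$ so that $Q$ fits in the torus. Constants $C$ below may depend on these data, but not on $N$, $K$, $\lambda$ or $\delta$. Let $\mathcal A_\delta$ be the set where $\|U_P-1\|\le\delta$ for all plaquettes in $Q$. At a point of $\mathcal A_{2\delta}$ we use an axial gauge, in which $\|U_e-1\|\le C\delta$ throughout $Q$. In this gauge $|\Ad(U_e)Y-Y|\le C\delta|Y|$.

\medskip\noindent{\it Step 3: the generator contains the Coulomb noise.} An infinitesimal gauge transformation $Y(\cdot)$ does not change $F$. It moves the link $e=(z,z')$ by $X_e=Y(z)-\Ad(U_e)Y(z')$. It differs from $\mathcal V_X$ only in its action on the $S_i$, and the difference gives
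\begin{equation}
\mathcal V_XF=\sum_{i=1,2}\Big\langle Z_i,\sum_{\gamma\text{ from }x_i}p_\gamma\Ad(U_\gamma)Y(\text{end of }\gamma)\Big\rangle .
\label{gauss}
\end{equation}
At a point of $\mathcal A_{2\delta}$ choose
\[
Y=\tfrac12\varphi_+(Z_1+Z_2)+\tfrac12\varphi\,(Z_1-Z_2).
\]
The right side of (\ref{gauss}) is then at least $(1-C\delta)|Z|^2$, while $\sum_e|X_e|^2\le[2(1+\eta)/r+C\delta]\,|Z|^2$. By the Cauchy--Schwarz inequality,
\begin{equation}
|\mathcal VF|^2\ge\Big(\frac r{2(1+\eta)}-C\delta\Big)|Z|^2\qquad\text{on }\mathcal A_{2\delta}.
\label{lower}
\end{equation}
For small $\delta$ the bracket is strictly larger than $r'/2$.

\medskip\noindent{\it Step 4: subtracting it.} Let $\chi(U)\in[0,1]$ be smooth and gauge invariant, equal to 1 on $\mathcal A_{3\delta/2}$ and to 0 outside $\mathcal A_{2\delta}$. Put
\[
\mathcal C=\Delta_{S_1}+\Delta_{S_2},\qquad\mathcal L'=\mathcal L+\frac\lambda2\Big(1-\chi-\frac{r'}2\chi\Big)\mathcal C .
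\]
The operator $\mathcal L'$ is symmetric for the same measure as $\mathcal L$, and
\[
\Gamma'(F)=\lambda(1-\chi)\big(|\mathcal VF|^2+|Z|^2\big)+\lambda\chi\big(|\mathcal VF|^2-\tfrac{r'}2|Z|^2\big).
\]
By (\ref{lower}) it is elliptic on the quotient. Let $\omega'$ be its stationary diffusion.

Let $h_1,h_2$ be Brownian motions of rate $\lambda r'/2$ starting at 1, independent of each other and of $\omega'$. They act on the quotient by $S_i\mapsto h_iS_i$, and this action commutes with $\mathcal L'$. So $(h_1,h_2)\cdot\omega'$ has the generator $\mathcal L'+\frac14\lambda r'\mathcal C$, which equals $\mathcal L$ on $\mathcal A_{3\delta/2}$. It also has the same initial law as $\omega$. By local uniqueness for the martingale problem, we can couple the two so that they agree until they leave the interior of $\mathcal A_{3\delta/2}$.

Let $\mathcal E$ be the event that $\omega$ stays in $\mathcal A_\delta$ up to time $T_0$. Lemma 3 gives
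\begin{equation}
\Prob(\mathcal E^c)\le C(T_0+1)\exp N(10-\delta^2/648\lambda).
\label{exit}
\end{equation}
On $\mathcal E$ the process $\omega'$ also stays in $\mathcal A_\delta$, and
\[
W_{T,f}=h_1(T)\,\hat H(\omega'_T)\,h_2(T)^{-1}\hat H(\omega'_0)^{-1}.
\]
Replace $\omega'_T$ by $\omega'_0$ on the right. The result is a quotient of two independent Brownian motions of rate $\lambda r'/2$, and so is a Brownian motion of rate $\lambda r'$. We define it to be $B_{\lambda r'T}$. On $\mathcal E$,
\begin{equation}
\|W_{T,f}-B_{\lambda r'T}\|=\|\hat H(\omega'_T)-\hat H(\omega'_0)\| .
\label{rest}
\end{equation}

\medskip\noindent{\it Step 5: the remainder is slow.} Consider the spread-out line
\[
\Psi=S_1\Big(\sum c_\gamma U_\gamma\Big)S_2^{-1}.
\]
On $\mathcal A_\delta$ we have $\|\Psi-\hat H\|\le C\delta$. By (\ref{J}), $\mathcal V_X\Psi$ equals $S_1(\sum_eJ_eX_e)S_2^{-1}$ there, up to an error of Hilbert--Schmidt norm at most $C\delta\sum_{e\subset Q}\|X_e\|_2$.

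Let $F=\re n^\dagger\Psi n'$, and define $R\in su(N)$ by $\langle R,X\rangle=\re n^\dagger S_1XS_2^{-1}n'$. Then $|R|^2\le1/N$. Up to errors of norm $C\delta/\sqrt N$, the $\mathcal V$-gradient of $F$ is $(J_eR)_e$, and $Z_1=R$, $Z_2=-R$. For small $\delta$ it follows that
\[
\Gamma'(F)\le\frac\lambda N\big(\|J\|^2-r'+C\delta\big)\le\frac{4\eta r\lambda}N\qquad\text{on }\mathcal A_\delta .
\]
Apply Lemma 2 to $\omega'$, with $\sigma_0T_0=4\eta\tau_0$. On $\mathcal E$, the quantity (\ref{rest}) is at most $\epsilon/3+C\delta$ for all $T\le T_0$, except with probability $\exp N(10-\epsilon^2/648\eta\tau_0)$.

The times $\lambda r'T$ and $\lambda rT$ differ by at most $2\eta\tau_0$. Apply Lemma 2 to $B$ on $O(1/\eta)$ overlapping intervals of length $4\eta\tau_0$; starting $B$ from Haar measure does not change the norms of its increments. This gives $\sup_T\|B_{\lambda r'T}-B_{\lambda rT}\|\le\epsilon/3$, except with probability $O(1/\eta)\exp N(10-c\epsilon^2/\eta\tau_0)$, where $c$ is absolute.

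Choose $\eta$ so that these two probabilities are below $\frac13e^{-N/\epsilon}$ for all $N$. Then choose $\delta$ as required above and with $C\delta\le\epsilon/3$. Finally choose $\lambda_0$ so that (\ref{exit}) is below $\frac13e^{-N/\epsilon}$. \done

\stmt{Corollary} Fix $\eta>0$ and $\tau_0$, and let $\lambda$ be small enough. With probability tending to 1 as $N\to\infty$, uniformly in even $K\ge K_0$, the spectral measure of $W_{T,f}$ is $\eta$-close to $\nu_{\lambda r_fT}$ for all $T$ with $\lambda r_fT\le\tau_0$.

\stmt{Proof} For $B$, use (A) at finitely many times and Lemma 2 between them. Unitary matrices that are close in norm have close spectra. By the Hoffman--Wielandt inequality they also have close spectral measures. Now apply Theorem 2. \done

\subsection{Proof of the hypothesis}

From here on $t$ is given by (\ref{t}). The quantities $u_*$, $t_*$, $\kappa$, $\theta_t$, $\alpha_N$ and $\ell$ are computed from the spectrum of $\overline W_T$. The transition can be reached by stretching the loop or, as in the first paper of~\cite{NN}, by varying the smearing parameter.

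\stmt{Theorem 3} Fix $d\ge3$, $L\ge2$, a profile, $f_0\in[0,1)$ and a small $\epsilon>0$. There are $\lambda_0>0$ and $K_0$ such that the following holds as $N\to\infty$, for every fixed $\lambda\le\lambda_0$ and every sequence of even sizes $K_N\ge K_0$. Write $\tau=\lambda r_{f_0}T$.
\begin{itemize}
\item[(i)] {\it The two phases.} If $\tau\le4-\epsilon$, then with probability tending to 1 the matrix $W_{T,f_0}$ has no eigenvalue in a fixed arc around $-1$. If $\tau\ge4+\epsilon$, every limit in law of its spectral measure almost surely has a positive analytic density.

\item[(ii)] {\it Critical size.} Let $f=f_0$ and $\alpha\in\R$. There is a $\mathcal G$-measurable $T$ with $|\tau-4|\le\epsilon$ at which $\alpha_N=\alpha$ with probability tending to 1. Every limiting density at this size has exactly one zero, which is a cube-root cusp.

\item[(iii)] {\it Critical smearing.} Fix $T$ with $\lambda r_1T\le4-\epsilon$ and $\lambda r_0T\ge4+\epsilon$. With probability tending to 1, exactly one $f_*\in(0,1)$ gives $t=t_*$. In every limit in law, the density has a gap of width proportional to $(f-f_*)^{3/2}$ as $f\downarrow f_*$. It has a cube-root cusp at $f_*$, and a minimum proportional to $(f_*-f)^{1/2}$ as $f\uparrow f_*$. The constants are those of (\ref{laws}). Moreover, $\alpha_N\to\alpha$ for
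\begin{equation}
f=f_*+(1-f_*)\,t_*\kappa^2\,\frac\alpha{\sqrt N}.
\label{window}
\end{equation}

\item[(iv)] {\it Universality.} Choose $(T,f)$ as in (ii) or as in (\ref{window}), and let $\theta_j$ be the eigenangles of $W_{T,f}$. Then the points
\[
N^{3/4}(\theta_j-\theta_t)/t\kappa
\]
converge in law to the Pearcey process with parameter $\alpha$. With $y=i(\theta_t-\pi)+t\kappa N^{-3/4}\xi$ and $\mathcal G$-measurable constants $\mathcal N_N$,
\begin{equation}
\mathcal N_N\,e^{iNg(u_*)y}\,\big\langle\det(e^{y/2}+e^{-y/2}W_{T,f})\,\big|\,\mathcal G\big\rangle\longrightarrow\zeta(\xi,\alpha)
\end{equation}
in probability, locally uniformly in $\xi\in\mathbb C$.
\end{itemize}

\stmt{Proof} Put $\bar\tau=\lambda r_1T$. By (\ref{rf}), $k=r_1/r_{f_0}$ is less than 1. We take $\epsilon$ so small that $(4+\epsilon)k\le4-\epsilon$. Apply Lemma 1 with $\epsilon/2$ in place of $\epsilon$, with $s_1=4-\epsilon$ and with $s_0=4/(1-k)$. Then apply the Corollary with $f=1$. With probability tending to 1, simultaneously for all $T$,
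\begin{equation}
|t_*-(4-\bar\tau)_+|\le\epsilon/2\qquad\text{if }\bar\tau\le s_0,
\label{tstar}
\end{equation}
and the spectral measure of $\overline W_T$ lies in $\mathcal M$ if $\bar\tau\le s_1$. Being $\eta$-close is a closed condition, so the same statements hold almost surely for any limit in law $\mu$ of this measure. By Theorem 1 and (B), the spectral measure of $W_{T,f}$ converges jointly with it to $\mu\boxtimes\nu_t$.

(i) The first claim is the Corollary for $f=f_0$, with $\eta$ smaller than the distance from $\pi$ to the support of $\nu_{4-\epsilon}$. For the second we need $t>t_*$, where $t=\tau-\bar\tau=(1-k)\tau$. This is automatic if $t>4$. Otherwise $\bar\tau\le s_0$. We then have both $t\ge4-\bar\tau+\epsilon$ and $t\ge(1-k)(4+\epsilon)\ge2\epsilon$, so (\ref{tstar}) gives $t>t_*$.

(ii) For $|\tau-4|\le\epsilon$ we have $\bar\tau\le s_1$, so $\alpha_N$ is continuous in $T$. By (\ref{tstar}), $t-t_*$ is within $\epsilon/2$ of $\tau-4$. Hence $\alpha_N$ exceeds $c\sqrt N$ at one end of the interval and is below $-c\sqrt N$ at the other. Take the first $T$ at which it equals $\alpha$. There $t-t_*\to0$, and (\ref{laws}) gives the cusp.

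(iii) As $f$ goes from 1 to 0, $t$ increases strictly from 0 to $\lambda r_0T-\bar\tau$. By (\ref{tstar}) this last value exceeds $t_*$. So $f_*$ exists and is unique, and
\[
t=t_*\Big(\frac{1-f}{1-f_*}\Big)^2,\qquad\sigma=\frac{2(f-f_*)}{t_*(1-f_*)}+O\big((f-f_*)^2\big).
\]
The claims follow from (\ref{laws}) and (\ref{scal}).

(iv) Given $\mathcal G$, the loop has the law of $B_t\overline W_T$ by Theorem 1. With probability tending to 1, the spectral measure of $\overline W_T$ lies in $\mathcal M$. The Proposition holds uniformly on $\mathcal M$, and this gives both limits. \done

\subsection{Summary of section}

At weak coupling, $\lambda r_fT$ plays the role of the two-dimensional area. The interactions enter the critical region only through $u_*$, $g(u_*)$, $t_*$ and $\kappa$. The exponents, the scaling function and the local eigenvalue statistics are exactly those of $d=2$.

\section{The bigger picture}

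Theorem 3 does not assume that the loop has the heat kernel distribution, and it does not use a mass gap or large $N$ factorization. It needs only an exact Brownian factor and a norm bound on the rest. This is how universality can be exact at a coupling where the heat kernel is only an approximation, which is the situation seen numerically in~\cite{LN}.

The price for not using factorization is that the critical point is random, although it is confined to $|\tau-4|\le\epsilon$. Some such allowance seems necessary in a statement that holds for every volume, since first order transitions are observed on tori at large $N$~\cite{KNN}. In a pure phase one expects $t_*$ and $\theta_{t_*}$ to fluctuate by $O(1/N)$, well inside the windows $N^{-1/2}$ and $N^{-3/4}$. We have not proved this. We have also proved the linear relation between $\alpha$ and the control parameter only for $f$, and not for $T$ or $\lambda$. Neither issue arises if $\lambda\to0$ is taken before $N\to\infty$. Theorem 2 then gives the heat kernel at time $\tau$, and (\ref{poly}) with $V=1$ gives the hypothesis for the unconditional average, with $\alpha=\sqrt{3N}(4/\tau-1)$.

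The program of~\cite{N}, which aims at the string tension, needs loops whose shape and thickness stay fixed in physical units. For those the box $Q$ grows as the lattice spacing shrinks, and Lemma 3 no longer makes the field small throughout it. That case remains open.

\end{document}
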